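# The Khavinson–Shapiro conjecture for entire data in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Khavinson and Shapiro conjectured in 1992 that ellipsoids are the only bounded domains on which the Dirichlet problem with entire data always has an entire solution. We prove this in the plane, with no assumption on the boundary. More generally, we determine all bounded plane domains on which the solution for every polynomial datum continues harmonically to the complement of a closed countable set disjoint from the closure of the domain. They are the Möbius images of ellipses and of annuli.

## 1. Introduction

Bell [B] solves the Dirichlet problem with rational data on a quadrature domain by a method resembling partial fractions. In the simply connected case the solutions are algebraic, as Ebenfelt [E] had found, but in general they are branched. On an ellipsoid there are no singularities at all for polynomial or entire data. Khavinson and Shapiro [KS] conjectured that each of the following properties characterizes ellipsoids among bounded domains (see the survey [KL]).

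* **(P)** Every polynomial datum has a polynomial solution.
* **(E)** Every entire datum has an entire solution.

**Previous results.** Ebenfelt [E], Hansen and Shapiro [HS], and Lundberg [L] showed that singularities occur for particular families of plane curves. Render [R] confirmed the conjecture in all dimensions for a large class of algebraic boundaries, under a positivity condition on the leading part of the defining polynomial. Bell, Ebenfelt, Khavinson and Shapiro [BEKS] proved that only on discs do all polynomial data, together with one datum having a pole in the domain, have rational solutions. Tikaradze [T] extended this result. Recently Shao and Zhan [SZ] proved that (P) characterizes ellipses among plane domains bounded by finitely many disjoint Jordan curves.

The proof in [SZ] is algebraic. Property (P) places the boundary on an algebraic curve, which can be studied at infinity. Property (E) gives only a possibly transcendental curve with no growth bound. To our knowledge, the conjecture for (E) has remained open in the plane.

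**New results.** An *ellipse* means the domain inside an ellipse or a circle. An *annulus* means the domain between two concentric circles. Functions are complex valued, and countable sets may be finite or empty.

**Theorem 1.** *For a bounded domain $\Omega\subset\mathbb C=\mathbb R^2$, the following are equivalent.*

(a) *$\Omega$ is an ellipse.*

(b) *Every entire function of $(x,y)$ agrees on $\partial\Omega$ with a function harmonic on $\mathbb R^2$.*

(c) *Every polynomial in $(x,y)$ agrees on $\partial\Omega$ with a function harmonic on $\mathbb R^2$.*

(d) *Every polynomial in $(x,y)$ agrees on $\partial\Omega$ with some $F+\overline G$, where $F,G$ are meromorphic in $\mathbb C$ and have no poles on $\overline\Omega$.*

The implication (b)⇒(a) is the planar conjecture for (E). The implication (c)⇒(a) contains both that conjecture and the theorem of Shao and Zhan. The implication (d)⇒(a) also covers polynomial data with rational solutions.

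Theorem 1 follows from a classification under a much weaker hypothesis.

**(H)** For every $p\in\mathbb C[z,w]$ there are a closed countable set $E_p\subset\mathbb C$, disjoint from $\overline\Omega$, and a harmonic function $u_p$ on $\mathbb C\setminus E_p$, such that $u_p(z)=p(z,\bar z)$ on $\partial\Omega$.

**Theorem 2.** *Let $\Omega\subset\mathbb C$ be a bounded domain.*

(i) *$\Omega$ satisfies (H) if and only if it is the image of an ellipse or an annulus under a Möbius transformation.*

(ii) *$\Omega$ satisfies (H) with all $E_p$ discrete if and only if it is an ellipse or an annulus.*

The singularities in (H) may be of any type and may depend on the datum. Single-valuedness of $u_p$ is essential, as quadrature domains show. Our method is two-dimensional and does not address the conjectures in higher dimensions.

**Method.** We study chains of reflections in the complexified boundary. These are the "complex lightning bolts" of [HS, L], where closed chains serve as obstructions. We use infinite chains instead. Under (H), the Schwarz reflection continues to a dynamical system of the kind studied in [LLMM]. If its degree exceeds two, we construct a bounded two-sided chain along which derivatives decay exponentially. This step combines Przytycki's geometric coding trees [P] with a forbidden-word count of the kind in Miller [Mr], and it needs no growth bound. Such a chain contradicts a uniqueness theorem for Wolff–Denjoy series. If the degree is at most two, a length–area argument identifies the domain.

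## 2. Two uniqueness lemmas

For $e,v\in\mathbb C^2$, let $dp(e)v$ denote the derivative of $p$ at $e$ in the direction $v$.

**Lemma 3.** *Let $\Gamma\subset\{w=\bar z\}$ be compact. Let $e_j$ be distinct points of $\mathbb C^2$, with only finitely many outside any neighbourhood of $\Gamma$. Let $v_j\ne0$ and $\sum|v_j|<\infty$. If*
$$\Big|\sum_j dp(e_j)v_j\Big|\le C\max_\Gamma|p|$$
*for all polynomials $p$, then every $e_j$ lies in $\Gamma$.*

*Proof.* Suppose $e_1\notin\Gamma$. Compact subsets of $\mathbb R^2\subset\mathbb C^2$ are polynomially convex, so some polynomial $q$ has $q(e_1)=1$ and $|q|<1/2$ on $\Gamma$. Only finitely many $e_j$ satisfy $|q(e_j)|\ge1/2$. Choose a polynomial $q_1$ with $q_1(e_1)=0$ and $dq_1(e_1)v_1=1$ that vanishes to second order at the other such points. For $p=q_1q^n$, the left side tends to $1$ and the right side tends to $0$. ∎

The one-variable form of the next lemma goes back to Beurling; see Sibilev [S] for a sharp version. We include a proof.

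**Lemma 4.** *Let $(e_j)_{j\in J}$, $J\subset\mathbb Z$, be a bounded family of distinct points of $\mathbb C^2$. Let $|v_j|\le C\theta^{|j|}$ with $0<\theta<1$. If $\sum_j dp(e_j)v_j=0$ for all polynomials $p$, then all $v_j=0$.*

*Proof.* Choose a linear form $\ell$ such that the numbers $t_j=\ell(e_j)$ are distinct, and such that $a_j=\ell(v_j)\neq0$ whenever $v_j\ne0$. This excludes only countably many proper subspaces of forms. Taking $p=\ell^{n+1}$ gives $\sum a_jt_j^n=0$ for all $n\ge0$. After renumbering and increasing $\theta$, we may assume the indices are positive.

The series $\Phi(z)=\sum a_j/(z-t_j)$ converges in $L^1_{\rm loc}$ and vanishes for large $|z|$. Take a disc $D$ containing all $t_j$ and an open set on which $\Phi=0$. Let $\Phi_n$ be the sum over $j\le n$, and fix $\eta\in(\theta,1)$. Since $\|\Phi-\Phi_n\|_{L^1(D)}=O(\theta^n)$, at almost every point of $D$ we have $|\Phi-\Phi_n|\le\eta^n$ for large $n$. Hence
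$$\phi_n=\min\{0,\ \max\{\log\eta,\ n^{-1}\log|\Phi_n|\}\}$$
converges almost everywhere to $(\log\eta)\mathbf 1_{\{\Phi=0\}}$.

If $\Phi_n\equiv0$, then $\phi_n$ is constant. Otherwise $|\nabla\phi_n|\le n^{-1}\sum_c|z-c|^{-1}$, where $c$ runs over the at most $2n$ zeros and poles of $\Phi_n$, counted with multiplicity. So $(\phi_n)$ is bounded in $W^{1,3/2}(D)$, and its limit lies in that space. A two-valued Sobolev function on a disc is constant. Thus $\Phi=0$ almost everywhere in $D$, and $\pi\sum a_j\delta_{t_j}=\bar\partial\Phi=0$. ∎

## 3. The complexified boundary and its chains

Assume (H) until the end of §7. Choose $E_p,u_p$ for monomials, and use finite unions and linear combinations for other $p$. Then $E_\infty=\bigcup_pE_p$ is countable.

Put $\Gamma=\{(z,\bar z):z\in\partial\Omega\}$, and write $A^*=\{\bar z:z\in A\}$. Write
$$du_p=\alpha_p(z)\,dz+\beta_p(\bar z)\,d\bar z,$$
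with $\alpha_p$ holomorphic off $E_p$ and $\beta_p$ holomorphic off $E_p^*$. The maximum principle and the interior gradient estimate give
$$|\alpha_p(a)|+|\beta_p(\bar a)|\le C_a\max_\Gamma|p|\qquad(a\in\Omega).\tag{1}$$

Let $p_0=zw$ and $\tau=u_{p_0}-|z|^2$. Then $\tau$ is real, $\Delta\tau=-4$, $\tau>0$ in $\Omega$, and $\tau=0$ on $\partial\Omega$. Since $\tau$ has no local minimum, every neighbourhood of a boundary point contains points outside $\overline\Omega$. In particular, $\partial\Omega$ has no isolated points.

Consider the closed holomorphic forms
$$\omega_p=dp-\alpha_p(z)\,dz-\beta_p(w)\,dw.$$
Near each point of $\Gamma$ we have $\omega_p=d\psi_p$, where $\psi_p$ is holomorphic and $\psi_p(z,\bar z)=p(z,\bar z)-u_p(z)$. Thus $\psi_p$ vanishes on $\Gamma$.

**Lemma 5.** *There are a closed set $E\subset E_\infty$ and a closed analytic curve $V\subset U\times U^*$, where $U=\mathbb C\setminus E$, such that:*

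1. *$\Gamma\subset V$, and $V$ is invariant under $(z,w)\mapsto(\bar w,\bar z)$;*
2. *neither coordinate is constant on any local branch of $V$;*
3. *every $\omega_p$ restricts to zero on the smooth part of $V$, wherever it is defined.*

*Proof.* We first show that $\omega_{p_0}\wedge\omega_q\not\equiv0$ for some $q$. Suppose not. Choose a point with $z,\bar w\notin E_\infty$ at which $\omega_{p_0}\ne0$, and a local primitive $\psi$ of $\omega_{p_0}$. Each $\omega_q$ then has a local primitive $\Phi_q(\psi)$. Taking mixed derivatives gives
$$\partial_z\partial_wq=\Phi_q''(\psi)\,\partial_z\psi\,\partial_w\psi+\Phi_q'(\psi).$$
Every polynomial has the form $\partial_z\partial_wq$. So polynomials span a space of dimension at most two on the germ of a level curve of $\psi$, which is impossible.

Fix such a $q$ and put $E=E_{p_0}\cup E_q$. Let $W\subset U\times U^*$ be the zero set of $\omega_{p_0}\wedge\omega_q$. At a point of $\Gamma$, both forms annihilate any limiting secant direction of $\Gamma$. Hence $\Gamma\subset W$.

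Only finitely many irreducible components of $W$ meet $\Gamma$. Let $V$ be the union of those containing infinitely many points of $\Gamma$. The set $\Gamma\setminus V$ is finite and open in $\Gamma$, hence empty. Each component of $V$ meets its mirror image in a nondiscrete set, so the two coincide. This proves 1. A coordinate line meets $\Gamma$ at most once, which proves 2.

On the normalization of a component, the preimage of $\Gamma$ has an accumulation point. Near that point $\psi_p$ vanishes identically, and hence so does $\omega_p$. By 2, $\omega_p$ is defined off a closed countable subset of this connected Riemann surface. The identity theorem gives 3. ∎

Call $z,\zeta\in U$ *neighbours*, and write $z\sim\zeta$, if $(z,\bar\zeta)\in V$. This relation is symmetric and closed in $U\times U$. Both projections of $V$ are open maps, so:

**(O)** If $z\sim\zeta$, then every point sufficiently near $z$ has a neighbour near $\zeta$.

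Call a point of $V$ *regular* if $V$ is smooth there and both projections are locally biholomorphic. Near a regular point, the relation is the graph of an anticonformal map. All but countably many points of $V$ are regular. Hence the neighbours of a countable set form a countable set, and the neighbours of a null set form a null set.

A *chain* is a finite or infinite sequence $(z_j)$ with $z_{j-1}\sim z_j$. It is *reduced* if $z_{j-1}\ne z_{j+1}$ for all $j$. Let $Z$ consist of $E_\infty$, the first coordinates of the nonregular points of $V$, and all points joined to these by chains. This set is countable. A chain with one point outside $Z$ avoids $Z$ altogether.

A chain avoiding $Z$ moves holomorphically with $z_0$. Precisely, there are holomorphic germs $x_j(t)$ with $x_0(t)=z_0+t$, with $x_j(0)=z_j$ for even $j$ and $x_j(0)=\bar z_j$ for odd $j$, such that the *edges*
$$e_j(t)=\begin{cases}(x_{j-1}(t),x_j(t)),&j\text{ odd},\\ (x_j(t),x_{j-1}(t)),&j\text{ even},\end{cases}$$
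lie on $V$. Write $e_j=e_j(0)$ and $v_j=e_j'(0)\neq0$. Put $c_j(p)=\alpha_p(z_j)x_j'(0)$ for even $j$, and $c_j(p)=\beta_p(\bar z_j)x_j'(0)$ for odd $j$. Lemma 5 gives $dp(e_j)v_j=c_{j-1}(p)+c_j(p)$. Therefore
$$\sum_{j=m+1}^n(-1)^j\,dp(e_j)v_j=(-1)^nc_n(p)-(-1)^mc_m(p).\tag{2}$$

**Lemma 6.** *No reduced chain $z_0,\dots,z_n$ with $n\ge1$ has both ends in $\Omega$.*

*Proof.* By (O), we may move such a chain off $Z$. After a further small move, any two germs $x_l,x_m$ that agree at $0$ agree identically.

Suppose $z_l=z_m$ for some $l<m$ of equal parity, and choose $m-l$ minimal. Since the chain is reduced, $m-l\ge4$. The edges $e_{l+1},\dots,e_m$ are then distinct, and $c_l(p)=c_m(p)$. Now (2) contradicts Lemma 4.

Otherwise $e_1,\dots,e_n$ are distinct. By (1), (2) and Lemma 3, they all lie in $\Gamma$. But the first coordinate of $e_1$ is $z_0\in\Omega$. ∎

## 4. The boundary is analytic

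**Proposition 7.** *The boundary of $\Omega$ consists of finitely many disjoint analytic Jordan curves. Near $\Gamma$, the relation $\sim$ is the graph of the Schwarz reflection $r$ in these curves.*

*Proof.* Suppose $V$ is singular at a point of $\Gamma$, which we translate to the origin. The germ $\psi=\psi_{p_0}$ vanishes on every branch of $V$ there, because $\psi(0)=0$ and $d\psi$ restricts to zero. Also $\partial_z\partial_w\psi=1$. Hence $\psi$ has order exactly two and is a reduced local equation of $V$.

After a rotation, the quadratic part of $\psi$ is $zw-\mu(z^2+w^2)$ with $\mu\ge0$. Thus
$$\tau=(2\mu-1)x^2-(2\mu+1)y^2+O(|z|^3).$$
Since $\tau>0$ in $\Omega$, we have $\mu\ge1/2$.

*Case $\mu>1/2$.* Near $0$, the set $\{\tau=0\}$ consists of two transverse analytic arcs, and $V$ is the union of their complexifications. The domain $\Omega$ contains one of the four sectors between the arcs. Let $r_1,r_2$ be the reflections in the arcs. For small $z\ne0$, the points $r_1z$ and $r_2z$ are distinct neighbours of $z$.

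The derivative of $r_2r_1$ at $0$ is a rotation, so some iterate $(r_2r_1)^n$ has derivative as close to $1$ as we wish. For small $z$ on the bisector of the sector, the reduced chain
$$z,\ r_1z,\ r_2r_1z,\ \dots,\ (r_2r_1)^nz$$
then has both ends in $\Omega$. This contradicts Lemma 6.

*Case $\mu=1/2$.* The quadratic part is $-(z-w)^2/2$, so both projections of the punctured germ of $V$ are two-to-one. Let $\iota_1,\iota_2$ be the involutions exchanging points with the same $z$ and the same $w$, respectively. They have no fixed points on the punctured germ. They differ, because $(z,w)$ determines the point.

The normalization of the germ consists of one or two discs. If there is one, both involutions have derivative $-1$ at its centre. If there are two, both branches are smooth and tangent to $w=z$. Each involution then exchanges the branches, with derivative $1$ in the coordinate $z$. In either case $\kappa=\iota_2\iota_1$ acts on some disc as
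$$\kappa(s)=s+cs^{l+1}+\cdots,\qquad c\ne0,\quad l\ge1.$$

By the Leau–Fatou flower theorem [M, §10], an attracting petal and a repelling petal overlap. So there is a nonempty open set of $s$ whose iterates $s_n=\kappa^n(s)$, $n\in\mathbb Z$, stay near $0$ and satisfy $ns_n^l\to-1/(lc)$ as $|n|\to\infty$. Consequently
$$\kappa'(s_n)=1-\frac{l+1+o(1)}{l\,n},\qquad |(\kappa^n)'(s)|=|n|^{-1-1/l+o(1)}.$$

Choose such an $s$ with first coordinate outside $Z\cup\partial\Omega$. The points $e_{2n}=s_n$ and $e_{2n+1}=\iota_1s_n$ are the edges of a two-sided chain. They tend to the origin, and $\sum|v_j|<\infty$. They are distinct, because a sequence obtained by alternating two fixed-point-free involutions is either periodic or injective.

The functions $\alpha_p,\beta_p$ are bounded near $0$, so $c_j(p)\to0$ as $|j|\to\infty$. By (2), $\sum_{j\in\mathbb Z}(-1)^jdp(e_j)v_j=0$ for all $p$. Since $e_0\notin\Gamma$, this contradicts Lemma 3.

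Thus $V$ is smooth along $\Gamma$. By its symmetry, the relation near each point of $\Gamma$ is the graph of an anticonformal involution. The fixed set of this involution is an analytic arc, which locally contains $\partial\Omega$. Each side of the arc lies in $\Omega$ or is disjoint from $\Omega$. Exactly one side lies in $\Omega$, since there are both interior and exterior points nearby. Hence $\partial\Omega$ locally equals the arc. Compactness finishes the proof. ∎

## 5. Continuing the Schwarz reflection

Let $T\subset U$ be the set of points joined to $\overline\Omega$ by a chain, including $\overline\Omega$ itself. The *depth* $d(z)$ is the least length of such a chain.

**Lemma 8.** *The set $T$ is open and $d$ is locally bounded. There is a locally Lipschitz map $\sigma:T\to T$ with the following properties.*

1. *$\sigma$ is the identity on $\overline\Omega$ and equals $r$ just outside $\partial\Omega$.*
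2. *On $T\setminus\overline\Omega$, the map $\sigma$ is antiholomorphic and $d(\sigma z)=d(z)-1$. For such $z$, the relation $\sim$ near $(z,\sigma z)$ is the graph of $\sigma$.*
3. *If $z\in T$ and $\zeta\sim z$, then either $\zeta=\sigma z$, or $\zeta\notin\overline\Omega$ and $\sigma\zeta=z$.*

*Proof.* Consider a reduced chain $z_0,\dots,z_n$, $n\ge1$, whose only point in $\overline\Omega$ is $z_n$. By (O), any pair $z_0'\sim z_1'$ near $(z_0,z_1)$ extends to a nearby reduced chain. If $z_n'\notin\overline\Omega$, append $r(z_n')\in\Omega$. The chain remains reduced because $z_{n-1}'\notin\overline\Omega$.

This construction, together with $r$ near $\partial\Omega$, shows that $T$ is open and $d$ is locally bounded. Moreover, for almost every $z_0'$ the new chain ends in $\Omega$, since the points joined to $\partial\Omega$ form a null set.

Suppose two such chains from $z_0$ have different second points. Perturb both so that they start at the same point and end in $\Omega$. Joining them contradicts Lemma 6. Hence all reduced chains from $z_0\in T\setminus\overline\Omega$ to $\overline\Omega$ have the same second point, which we call $\sigma z_0$.

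A shortest chain is reduced, so $d(\sigma z_0)=d(z_0)-1$. The perturbation shows that $\sigma$ is continuous at $z_0$ and that the relation near $(z_0,\sigma z_0)$ is its graph. So $\sigma$ is antiholomorphic there, apart from isolated singularities, which are removable. Setting $\sigma=\mathrm{id}$ on $\overline\Omega$ gives 1, 2 and the Lipschitz property.

For 3, suppose first that $z\notin\overline\Omega$ and $\zeta\ne\sigma z$. Then $\zeta\notin\overline\Omega$, and $\zeta,z,\sigma z,\dots$ is a reduced chain to $\overline\Omega$. Thus $\sigma\zeta=z$. If $z\in\overline\Omega$ and $\zeta\notin\overline\Omega$, then $\sigma\zeta=z$ by definition.

Finally, suppose both points lie in $\overline\Omega$. Perturb them to $z'\sim\zeta'$ with $z'\in\Omega$ and $\zeta'\notin\partial\Omega$. Lemma 6 gives $\zeta'\notin\overline\Omega$. Hence $\zeta\in\partial\Omega$ and $z'=\sigma\zeta'=r(\zeta')$. In the limit, $\zeta=z=\sigma z$. ∎

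Call $\zeta\notin\overline\Omega$ a *child* of $z$ if $\sigma\zeta=z$. Iterating defines the *descendants of generation* $n$, with $z$ itself as generation $0$. We write $|D\sigma^n|$ for the conformal factor of $\sigma^n$.

Let $T_0$ be the component of $T$ containing $\overline\Omega$. By continuity, $\sigma(T_0)\subset T_0$.

## 6. The degree is at most two

This section proves the central step.

**Proposition 9.** *There is $k\in\{1,2\}$ such that almost every point of $T_0$ has exactly $k$ neighbours in $T_0$, and no point of $T_0$ has more.*

### 6.1. A metric of finite area

Enumerate $Z=\{y_1,y_2,\dots\}$ and put
$$\rho(z)=\frac1{(2+|z|)\log(2+|z|)}+\sum_j2^{-j}\frac{\mathbf 1_{\{|z-y_j|<1/2\}}}{|z-y_j|\log(1/|z-y_j|)}.$$
Then $\rho\in L^2(\mathbb C)$, and $\rho$ has a positive lower bound on every compact set. The $\rho$-length of a path is $\int\rho\,|dz|$. The radial integrals of the terms of $\rho$ diverge at $\infty$ and at the points $y_j$. Therefore:

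**(C)** For $a\notin Z$ and $M<\infty$, all paths from $a$ of $\rho$-length at most $M$ lie in one compact set disjoint from $Z$. In particular, this set lies in $U$.

For $z\in T\setminus Z$ define
$$\rho_*(z)^2=\sum_{n\ge0}\ \sum_{\zeta}\frac{\rho(\zeta)^2}{|D\sigma^n(\zeta)|^2},$$
where $\zeta$ runs over the descendants of $z$ of generation $n$. Put $\rho_*=\infty$ on $T\cap Z$. Then $\rho_*\ge\rho$.

Let $Q\subset T$ be compact. If $\zeta$ is a descendant of generation $n$ of a point of $Q$, then $0\le d(\zeta)-n\le\max_Qd$. So each $\zeta$ occurs for at most $1+\max_Qd$ values of $n$. A change of variables gives
$$\int_Q\rho_*^2\le(1+\max_Qd)\int_{\mathbb C}\rho^2<\infty .$$

Call $a\in T$ *good* if $\rho_*(a)<\infty$ and $\rho_*(z)/|z-a|$ is integrable near $a$. By Fubini's theorem, almost every point is good. Polar coordinates show that almost every segment in $T$ issuing from a good point has finite $\rho_*$-length. Hence any two good points of a connected open set $A\subset T$ are joined in $A$ by a polygonal path of finite $\rho_*$-length.

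**Lemma 10.** *Let $\gamma:[0,1]\to T$ be a piecewise smooth path of finite $\rho_*$-length, with $\gamma(0)\notin Z$. Every neighbour of $\gamma(0)$ is the initial point of a unique path $\tilde\gamma$, called a lift, with $\tilde\gamma(s)\sim\gamma(s)$ for all $s$. Distinct lifts differ at every time.*

*If $\gamma$ avoids $\overline\Omega$ and $\tilde\gamma(0)$ is a child of $\gamma(0)$, then every $\tilde\gamma(s)$ is a child of $\gamma(s)$, and $\tilde\gamma$ has finite $\rho_*$-length.*

*Proof.* By (C), $\gamma$ avoids $Z$. So lifts exist locally, and two lifts that agree once agree always. A lift on $[0,s_0)$ extends to $s_0$ if it has a limit point in $U$ as $s\uparrow s_0$. Indeed, that limit point gives a regular point of $V$.

Such a limit point exists if $\tilde\gamma(s)=\sigma\gamma(s)$ for $s$ arbitrarily close to $s_0$. Otherwise, by Lemma 8, $\tilde\gamma(s)$ is a child of $\gamma(s)$ for all $s$ near $s_0$. For these $s$, the definition of $\rho_*$ gives
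$$\rho_*(\tilde\gamma)|\tilde\gamma'|\le\rho_*(\gamma)|\gamma'|,\tag{3}$$
and (C) supplies the limit point.

If $\gamma$ avoids $\overline\Omega$, then $\sigma\circ\gamma$ is itself a lift. Every other lift therefore consists of children, and (3) applies. ∎

Lifts lie in $T$, so a lift that starts in $T_0$ stays there. Thus all good points of $T_0$ have the same number $k\in\{1,2,\dots,\infty\}$ of neighbours in $T_0$. By (O), no point of $T_0$ has more. We now assume $k\ge3$ and derive a contradiction.

### 6.2. A coding tree

Every component of $T_0\setminus\overline\Omega$ contains an exterior collar of a boundary curve. So there are finitely many components $A_1,\dots,A_N$. Choose a good point $o_i\in A_i$ all of whose neighbours are good. It has at least two children in $T_0$, and we select two.

Label the $2N$ selected children $a_\lambda$ by *letters* $\lambda$. Define $i(\lambda)$ and $j(\lambda)$ by
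$$a_\lambda\in A_{i(\lambda)},\qquad \sigma a_\lambda=o_{j(\lambda)}.$$
Choose a path $\gamma_\lambda$ in $A_{i(\lambda)}$ from $o_{i(\lambda)}$ to $a_\lambda$, of finite $\rho_*$-length.

A *word* is a sequence $I=\lambda_1\cdots\lambda_n$ with $j(\lambda_m)=i(\lambda_{m+1})$ for $m<n$. Every word has exactly two extensions by one letter on the left.

Define paths $P_I$ inductively. Let $P_\lambda=\gamma_\lambda$. Let $P_{\lambda I}$ be $\gamma_\lambda$ followed by the lift of $P_I$ that starts at $a_\lambda$. These lifts exist by Lemma 10.

The path $P_I$ has $n$ pieces. Let $\gamma_I$ be its last piece, parametrized on $[0,1]$, and let $a_I$ be its endpoint. Uniqueness of lifts gives two facts.

* $P_I$ is the concatenation of $\gamma_{\lambda_1},\gamma_{\lambda_1\lambda_2},\dots,\gamma_{\lambda_1\cdots\lambda_n}$.
* If $\lambda I$ and $\lambda'I$ are the two left extensions of $I$, then $\gamma_{\lambda I}(s)$ and $\gamma_{\lambda'I}(s)$ are distinct children of $\gamma_I(s)$.

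Hence, as $I$ runs over the words ending in a fixed letter $\lambda$, the points $\gamma_I(s)$ are distinct descendants of $\gamma_\lambda(s)$. Therefore
$$\sum_I\rho(\gamma_I)^2|\gamma_I'|^2\le\rho_*(\gamma_\lambda)^2|\gamma_\lambda'|^2.\tag{4}$$

Give a word $I$ of length $n$ the weight
$$m(I)=\int_{\gamma_I}\rho\,|dz|+\frac{\rho(a_I)}{|D\sigma^n(a_I)|}.$$
The first terms are square summable, by (4) and Minkowski's integral inequality. The second terms are square summable because $\rho_*(o_i)<\infty$. Thus
$$\sum_Im(I)^2<\infty.\tag{5}$$

### 6.3. Avoiding heavy words

Put $\theta=9/10$. Let $B_n$ be the number of words of length $n$ with $m(I)>\theta^n$. By (5), $B_n\le C\theta^{-2n}$. Since $\theta^{-2}<3/2$, we can choose $n_0\ge2$ such that
$$\sum_{l\ge n_0}B_l(2/3)^{l-2}\le\tfrac12 .$$
Call a word of length $n\ge n_0$ *heavy* if $m(I)>\theta^n$. Call a word *clean* if no block of consecutive letters in it is heavy.

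Fix a letter $\lambda$. Let $\nu_n$ be the number of clean words of length $n$ ending in $\lambda$. Thus $\nu_1=1$, and we put $\nu_0=1$. We claim that $\nu_{n+1}\ge\frac32\nu_n$ for all $n\ge1$.

Assume this for smaller indices. Then $\nu_{n+1-l}\le(2/3)^{l-2}\nu_n$ for $2\le l\le n+1$. If a one-letter left extension of a clean word is not clean, it consists of a heavy word followed by a clean or empty word. Hence
$$\nu_{n+1}\ge2\nu_n-\sum_{l=n_0}^{n+1}B_l\,\nu_{n+1-l}\ge\tfrac32\nu_n .$$
This proves the claim. By König's lemma, there is an infinite sequence of clean words $I_1=\lambda,I_2,\dots$, each a one-letter left extension of the previous one.

### 6.4. The contradiction

Take such sequences $(I_n)$ and $(I_n')$ for the two letters with $j(\lambda)=1$. Put
$$z_0=o_1,\qquad z_n=a_{I_n},\qquad z_{-n}=a_{I_n'}\qquad(n\ge1).$$
This is a two-sided chain avoiding $Z$. Its points are distinct: the depth determines $|n|$, and $\sigma^{n-1}z_{\pm n}=z_{\pm1}$ with $z_1\neq z_{-1}$. So its edges are distinct too.

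For a clean word $I$, the $\rho$-length of $P_I$ is at most the sum of the weights of its initial blocks. It is therefore at most $n_0\sup_J m(J)+\sum_n\theta^n$. By (C), the whole chain lies in a compact set $K$ disjoint from $Z$. Since $\rho$ is bounded below on $K$, the second term of the weight gives
$$|x_n'(0)|=|D\sigma^{|n|}(z_n)|^{-1}\le C\theta^{|n|}.$$
Hence $|v_n|\le C'\theta^{|n|}$.

Each $\alpha_p$ is bounded on $K$ and each $\beta_p$ is bounded on $K^*$, because $K\cap E_p=\emptyset$. So $c_n(p)\to0$ as $|n|\to\infty$, and (2) yields
$$\sum_{n\in\mathbb Z}(-1)^ndp(e_n)v_n=0\qquad\text{for every polynomial }p.$$
This contradicts Lemma 4 and proves Proposition 9. ∎

## 7. Identifying the domain

**Lemma 11.** *Almost every horizontal line and almost every vertical line is contained in $T_0$.*

*Proof.* By Proposition 9, a point of $T_0\setminus\overline\Omega$ has at most one child in $T_0$, and a point of $\overline\Omega$ has at most two. So on $T_0$, the map $\sigma^n$ takes each value outside $\overline\Omega$ at most once. It takes every value at most $2n+1$ times.

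Choose $\chi\in C_c^\infty(T_0)$ equal to $1$ near $\overline\Omega$. Let $d_0$ bound the depth on its support. Define, almost everywhere on $T_0$,
$$g=\sum_{n\ge1}\frac1n|\nabla(\chi\circ\sigma^n)|+\sum_{n\ge0}2^{-n}(\rho\circ\sigma^n)|D\sigma^n|,$$
and put $g=0$ elsewhere.

In the first sum, $\|\nabla(\chi\circ\sigma^n)\|_2\le\|\nabla\chi\|_2$, and the $n$th term vanishes unless $n<d\le n+d_0$. So at most $d_0$ of these terms are nonzero at any point. In the second sum, the $n$th term has $L^2$ norm at most $2^{-n}\sqrt{2n+1}\,\|\rho\|_2$. Hence $g\in L^2(\mathbb C)$.

Almost every horizontal or vertical line has three properties:

* it avoids $Z$;
* $g$ is locally integrable on it;
* it meets the set of points joined to $\partial\Omega$ by chains in a set of length zero.

By the last property, $|D\sigma^n|$ computes the speed of $\sigma^n$ almost everywhere along the part of the line in $T_0$. We claim that such a line lies in $T_0$ if it meets $T_0$.

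If not, it contains a segment $[a,b)\subset T_0$ with $b\notin T_0$. Each path $\sigma^n([a,b))$ has finite $\rho$-length, so it lies in a compact subset of $U$. Suppose $d$ were bounded along a sequence in the segment tending to $b$. Then a limit of the chains $z,\sigma z,\dots,\sigma^{d(z)}z$ would join $b$ to $\overline\Omega$. This would give $b\in T$, and hence $b\in T_0$.

So $d\to\infty$ along the segment. For every $n\ge d(a)$, the function $\chi\circ\sigma^n$ therefore falls from $1$ to $0$ on it. The integral of $g$ over the segment then dominates a tail of the harmonic series, a contradiction. This proves the claim.

The claim gives a horizontal line through $\Omega$ contained in $T_0$. Every vertical line meets it, so almost every vertical line lies in $T_0$. The same argument then applies to horizontal lines. ∎

**Proof of necessity in Theorem 2(i).** Choose a good point $b\in\Omega$, and let $b_1,\dots,b_k$ be its children in $T_0$. The function
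$$h(z)=\frac1{\overline{\sigma z}-\bar b}$$
is meromorphic on $T_0\setminus\overline\Omega$. Its poles are the $b_i$, and they are simple.

Take small disjoint closed discs about the $b_i$. Every point near $b$ has a child in each disc, and so has no other child in $T_0$. Hence $h$ is bounded outside the discs. It is also at most two-to-one, so its Dirichlet integral outside the discs is finite.

Let $O$ be the complement in $\mathbb C$ of $\overline\Omega$ and the discs. By Lemma 11, $h$ is defined almost everywhere in $O$, and it is smooth along the part in $O$ of almost every coordinate line. Its distributional derivatives in $O$ are therefore its pointwise derivatives. So $\bar\partial h=0$, and Weyl's lemma extends $h$ holomorphically to $O$. Being bounded, it also extends to $\infty$.

Thus $h$ is meromorphic on $\widehat{\mathbb C}\setminus\overline\Omega$, with exactly $k\le2$ poles. We finish with a classical argument from the theory of quadrature domains (cf. [AS]).

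In the coordinate $\xi=1/(z-b)$, the components of $\widehat{\mathbb C}\setminus\overline\Omega$ are bounded analytic Jordan domains with disjoint closures. On their boundaries $h=\bar\xi$. Let $R$ be a Riemann map from $\mathbb D$ onto one component, in this coordinate. The formula
$$R(t)=\overline{h(R(1/\bar t))},\qquad|t|\ge1,$$
extends $R$ to a rational function. Its degree is the number of poles of $h$ in that component. So these degrees add up to $k\le2$.

If all the degrees are one, the complement of $\Omega$ consists of one or two disjoint round discs. Then $\Omega$ is a Möbius image of a disc or an annulus.

Otherwise there is a single component, and $\deg R=2$. Let $\iota$ be the Möbius involution with $R\circ\iota=R$. The map $R$ is univalent near $\overline{\mathbb D}$, so $\overline{\mathbb D}$ and $\iota(\overline{\mathbb D})$ are disjoint. After a Möbius change of $t$, these discs are $\{|t|\ge s\}$ and $\{|t|\le1/s\}$, with $s>1$.

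The involution exchanges these discs, so $\iota(t)=\varepsilon/t$ with $|\varepsilon|=1$. A rotation makes $\varepsilon=1$. Then $R$ is a Möbius transformation of $t+1/t$. The map $t+1/t$ sends $\{|t|>s\}$ onto the exterior of an ellipse. Hence $\Omega$ is a Möbius image of an ellipse. ∎

## 8. Completion of the proofs

For each model domain, the Schwarz reflection extends to an antiholomorphic map $\sigma:\widehat{\mathbb C}\setminus\Omega\to\widehat{\mathbb C}$. We record this map and a finite set $\Lambda$.

* For the unit disc, $\sigma z=1/\bar z$ and $\Lambda=\emptyset$.
* For the ellipse with exterior $\{t+1/t:|t|>s\}$, we have $\sigma(t+1/t)=\bar t/s^2+s^2/\bar t$ and $\Lambda=\{\infty\}$.
* For $\{1<|z|<s\}$, we have $\sigma z=1/\bar z$ on $|z|\le1$ and $\sigma z=s^2/\bar z$ on $|z|\ge s$. Here $\Lambda=\{0,\infty\}$.

In each case, the points that reach $\overline\Omega$ in at most $n$ steps form a compact set $Q_n$. These sets satisfy $Q_n\subset\operatorname{int}Q_{n+1}$ and exhaust $\widehat{\mathbb C}\setminus\Lambda$. In the last two cases, every point outside $\overline\Omega\cup\Lambda$ has exactly one preimage, and $\sigma$ is locally injective at that preimage. All these properties are Möbius invariant.

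**Sufficiency in Theorem 2(i).** Let $\Omega$ be a bounded Möbius image of a model, and let $u$ solve the Dirichlet problem with datum $p$. Let $r$ be the reflection near $\partial\Omega$. The function
$$v(z)=p(z,\overline{rz})+p(rz,\bar z)$$
is harmonic near $\partial\Omega$, is invariant under $r$, and equals $2p$ on $\partial\Omega$. The reflection principle, applied to $u-v/2$, extends $u$ across the boundary by
$$u(z)=p(z,\overline{\sigma z})+p(\sigma z,\bar z)-u(\sigma z).\tag{6}$$
Applying (6) successively on $Q_1,Q_2,\dots$ extends $u$ harmonically to $\mathbb C\setminus\Sigma$, where
$$\Sigma=\mathbb C\cap\Big(\Lambda\cup\bigcup_{n\ge1}\sigma^{-n}(\infty)\Big).$$
This set is disjoint from $\overline\Omega$ and meets each $Q_n$ in a finite set. So it is closed and countable, and (H) holds.

**Proof of Theorem 2(ii).** For an ellipse, $\Sigma$ is empty. For an annulus, $\Sigma$ consists of the centre.

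Now let $\Omega$ be any other domain in (i). Then $\Lambda\ne\emptyset$. Also $\infty\notin\Lambda$, since otherwise the Möbius map could be chosen to be a similarity. Put $q_0=\infty$ and $q_{-1}=\sigma(\infty)$, and let $q_{n+1}$ be the preimage of $q_n$ for $n\ge0$. These points are distinct, and they accumulate on $\Lambda\subset\mathbb C$.

Take $p=zw$. Then (6) reads
$$u(z)+u(\sigma z)=2\operatorname{Re}(z\,\overline{\sigma z}).$$
Since $u$ is harmonic near $q_{-1}$, this gives $u(z)=2\operatorname{Re}(z\bar q_{-1})+O(1)$ as $z\to\infty$. The preimage $\zeta$ of $z$ satisfies $\zeta=q_1+O(1/|z|)$, so
$$u(\zeta)=2\operatorname{Re}\big(z(\bar q_1-\bar q_{-1})\big)+O(1).$$
Thus $u$ is unbounded near $q_1$. By (6), it is unbounded near every $q_n$ with $n\ge1$.

The complement of a closed countable set is connected, so the continuation of $u$ is unique. Hence every admissible $E_{zw}$ contains all these points, and it cannot be closed and discrete. ∎

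**Proof of Theorem 1.** The implication (a)⇒(b) is the theorem of Khavinson and Shapiro [KS]. The implications (b)⇒(c)⇒(d) are immediate.

If (d) holds, Theorem 2(ii) shows that $\Omega$ is an ellipse or an annulus. On an annulus with centre $a$, the solution for the datum $|z-a|^2$ is $A+B\log|z-a|$ with $B\ne0$. If this equalled $F+\overline G$, then $F'=B/(2(z-a))$ would have a nonzero residue, which is impossible for a meromorphic $F$. Hence $\Omega$ is an ellipse. ∎
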